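\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\eps}{\varepsilon}
\newcommand{\Ld}{\Lambda}\newcommand{\dec}{\mathrm{dec}}
\newcommand{\cC}{\mathcal C}\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}\newcommand{\cJ}{\mathcal J}
\newcommand{\cB}{\mathcal B}\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\dv}{div}

\title[On ergodicity of conditioned Gibbs measures]
{On ergodicity of Gibbs measures conditioned\\ on mass and momentum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
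We consider the defocusing nonlinear Schr\"odinger equation (NLS) on the circle and its Gibbs measures with prescribed mass and momentum. We prove that these measures are ergodic, and in fact weakly mixing, for a generic smooth Hamiltonian perturbation of NLS conserving mass and momentum. The perturbations have compact Hessians on $L^2$, so the power nonlinearity is neither truncated nor smoothed. The result holds for every even power, including the integrable cubic one. Ergodicity of the unperturbed non-integrable equation remains open.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the defocusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
iu_t+u_{xx}=|u|^{p-2}u,\qquad (x,t)\in\T\times\R,
\end{equation}
where $\T=\R/2\pi\Z$ carries its normalized measure and $p\ge4$ is an even integer. In terms of the Fourier coefficients of $u$, it reads $i\dot u_n=\partial(H_2+V)/\partial\bar u_n$, with
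\[
H_2(u)=\sum_n n^2|u_n|^2,\qquad V(u)=\frac2p\int_\T|u|^p .
\]
We call a function \emph{symmetric} if it is invariant under all the maps $u\mapsto e^{i\alpha}u(\cdot+y)$. Every symmetric Hamiltonian conserves the mass $M=\sum|u_n|^2$ and the momentum $P=\sum n|u_n|^2$.

In finite dimensions, the ergodic hypothesis asserts that a typical Hamiltonian flow is ergodic once its known conserved quantities are fixed. Oxtoby and Ulam \cite{OU} proved a statement of this kind for measure preserving homeomorphisms. For smooth Hamiltonians it is false: KAM theory yields invariant sets of positive measure that survive all small perturbations \cite{MM}.

For \eqref{NLS}, the Gibbs measure was constructed by Lebowitz, Rose and Speer \cite{LRS}, and Bourgain \cite{B} proved that it is invariant. The question of its ergodicity goes back to these authors. The energy is almost surely infinite, but the mass and the momentum are finite and have to be fixed. For this reason, Oh and Quastel \cite{OQ} constructed the Wiener measure $\gamma_{a,b}$ conditioned on $M=a$ and $P=b$, for every $a>0$ and $b\in\R$, and proved that $Z^{-1}e^{-V}d\gamma_{a,b}$ is invariant. We recall the definition of $\gamma_{a,b}$ in Subsection \ref{S:wiener}.

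The published ergodicity theorems for Gibbs measures of dispersive equations that we know of need a reservoir. It can be an external noise \cite{CFL,T}, or an infinite spatial domain, as in \cite{JP} and in the recent proof of mixing for KdV with white noise data on the line \cite{ZL}. For closed systems, the results point the other way: invariant tori of full dimension have been constructed for smooth data or weakly interacting particles \cite{B2,BP,DFP}. Our aim is to show that, near NLS and at the regularity of the Gibbs measure, ergodicity is nevertheless the typical behavior.

We consider the equations
\begin{equation}\label{NLSW}
iu_t+u_{xx}=|u|^{p-2}u+\nabla W(u),\qquad \nabla W=\partial W/\partial\bar u,
\end{equation}
and their conditioned Gibbs measures
\[
d\mu^W_{a,b}=Z^{-1}e^{-V-W}d\gamma_{a,b}.
\]
Fix $s\in(\frac12-\frac1p,\frac12)$ and $r\in(\frac1s,\infty)$. Let $Y\subset H^s\cap L^\infty$ be the Sobolev space with norm $\|\langle\partial_x\rangle^su\|_{L^r}$. It has full measure under $\gamma_{a,b}$. Put $\omega(u)=(1+\|u\|_Y)^p$. For a smooth real function $W$ on $H^s$ and $k\ge2$, set
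\begin{align*}
\|W\|_k={}&\sup_{\|u\|_{H^s}\le k}\ \sum_{j=0}^k\|D^jW(u)\|_{H^s}\\
&+\sup_{u\in Y,\ \|u\|_{L^2}\le k}
\bigg(\frac{|W(u)|}{1+\|u\|_{L^p}^p+\|u\|_Y}
+\frac{\|D^2W(u)\|_{L^2}}{\omega(u)}\bigg).
\end{align*}
Here the derivatives are normed as multilinear forms on the indicated spaces. Thus $\|W\|_k$ controls $k$ derivatives on the phase space $H^s$. It also controls the Lipschitz constant of $\nabla W$ on $L^2$, with a weight of the kind that the power nonlinearity itself requires.

Let $\cC$ be the set of smooth real functions of finitely many Fourier coefficients, and $\cC_{\rm sym}$ the subset of symmetric ones. Our space of perturbations is the Fr\'echet space $\cW$ obtained by closing $\cC_{\rm sym}$ in these norms. The first theorem provides the dynamics.

\begin{maintheorem}\label{thm1}
Let $W\in\cW$, $a>0$ and $b\in\R$. Then $\mu^W_{a,b}$ is a probability measure. For $\mu^W_{a,b}$-almost all initial data, \eqref{NLSW} has a unique solution in $C(\R;L^2)\cap L^p_{\rm loc}(\R;Y)$. These solutions define a flow preserving $\mu^W_{a,b}$.
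\end{maintheorem}

Our main result is the following.

\begin{maintheorem}\label{thm2}
Let $\pi$ be any Borel probability measure on $(0,\infty)\times\R$. There is a dense $G_\delta$ set of $W\in\cW$ such that, for $\pi$-almost every $(a,b)$, the flow of \eqref{NLSW} is weakly mixing, and in particular ergodic, with respect to $\mu^W_{a,b}$.
\end{maintheorem}

Taking a point mass for $\pi$ gives ergodicity at any prescribed mass and momentum. Taking $\pi$ equivalent to Lebesgue measure shows that, for generic $W$, the measures $\mu^W_{a,b}$ are the ergodic components of the Gibbs measure with a mass cutoff. Every measurable conserved quantity is then a function of $M$ and $P$.

The proof turns finitely many high Fourier modes into a source of noise for the low ones. A small perturbation detaches these modes from the rest of the equation. We arrange their phases into a clock with one fast hand and $d$ slow dials, each with about $K$ positions. At each tick the low modes receive a kick of size $\delta$, selected by the reading of the dials. Smallness in $C^k$ forces $\delta=K^{-k-2}$, so about $\delta^{-2}$ ticks are needed for an effect. But the readings do not repeat for $K^d$ ticks, which is much longer if $d\ge2k+6$. In an infinite dimensional system, that many dials are available for every $k$. The argument uses no information on the long time behavior of NLS.

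We end the introduction with three remarks.

\begin{remark}
For $W\in\cW$ and $u\in Y$, the Hessian $D^2W(u)$ is compact on $L^2$, while $D^2V(u)$ is not compact unless $u=0$. Hence \eqref{NLSW} retains the high frequency interactions of NLS, and no Galerkin truncation of NLS is of this form. If $W$ is as in Theorem \ref{thm2}, these equations exhibit a complete cascade: almost every orbit is dense in the sphere $\{M=a\}$ of $L^2$, and is therefore unbounded in $H^\sigma$ for every $\sigma>0$. Indeed, by \eqref{pos} and \eqref{marg} below, every nonempty open subset of $\{\sum_{|n|\le N}|u_n|^2<a\}\subset\C^{2N+1}$ has positive measure. By ergodicity, almost every orbit is weakly dense in the ball, hence dense in the sphere.
\end{remark}

\begin{remark}
Theorem \ref{thm2} does not decide the case $W=0$, $p\ge6$, which is the original question. No argument that ignores the value of $p$ can do so, since the cubic equation is integrable. What the theorem says about NLS itself is that it has no stable obstruction to ergodicity. If a conserved function of \eqref{NLS} is a limit in $\gamma_{a,b}$-probability of conserved functions of \eqref{NLSW} as $W\to0$, then it is almost surely constant. In particular, no KAM theorem can give persistence in $\cW$ of a nontrivial invariant set, even for $p=4$.
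\end{remark}

\begin{remark}
Several ingredients come from earlier work. The category argument is that of \cite{OU,H}, and the use of long periodic orbits recalls the constructions of Anosov and Katok \cite{AK}. That invariant tori can be destroyed when the dimension is large compared with the smoothness is known; see \cite{CW}. That a frozen random potential acts as noise along a trajectory which does not return is the principle behind \cite{KP}. Our estimate for time averages is a discrete form of the forward and backward martingale decomposition of Lyons and Zheng \cite{LZ}. The use of an invariant measure to construct the flow follows Bourgain \cite{B}.
\end{remark}

\noindent{\bf Notation.} $\Pi_N$ is the projection onto the modes $S_N=\{|n|\le N\}$. These projections are uniformly bounded and converge strongly on $L^p$ and on $Y$. With $\kappa=s-\frac1r>0$, Bernstein's inequality gives
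\begin{equation}\label{bern}
\|u-\Pi_Lu\|_{L^\infty}\lesssim L^{-\kappa}\|u\|_Y .
\end{equation}
We write $X_G$ for the Hamiltonian vector field of $G$. In the coordinates $u_n=\sqrt{I_n}e^{-i\theta_n}$, it is given by $\dot\theta_n=\partial G/\partial I_n$, $\dot I_n=-\partial G/\partial\theta_n$.

\section{Proof of Theorem \ref{thm1}: Construction of the flow}

\subsection{The conditioned Wiener measure}\label{S:wiener}

We recall the construction of \cite{OQ} in our normalization. Under the Wiener measure $\gamma$, the $u_n$ are independent centered complex Gaussian variables with $\E|u_n|^2=(1+n^2)^{-1}$. For a finite or cofinite set $A\subset\Z$, let $M_A$ and $P_A$ be the parts of $M$ and $P$ indexed by $A$, with series summed symmetrically. We abbreviate $M_N=M_{S_N}$ and $P_N=P_{S_N}$. The characteristic function of $(M_A,P_A)$ is
\[
(\sigma,\tau)\longmapsto\prod_{n\in A}\Big(1-i\frac{\sigma+n\tau}{1+n^2}\Big)^{-1}.
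\]
Each factor has modulus at most one, and the product of any three factors is integrable. Hence, if $|A|\ge3$, then $(M_A,P_A)$ has a bounded, uniformly continuous density $\rho_A$. Among sets containing a fixed triple, these densities are uniformly bounded, and convergence in law implies their uniform convergence.

For cofinite $A$ we have
\begin{equation}\label{pos}
\rho_A>0\quad\text{on }(0,\infty)\times\R .
\end{equation}
Indeed, for large $N$ we have $\rho_A=\rho_{A\cap S_N}*\rho_{S_N^c}$. The first factor is positive on the cone $\{|y|<Nx\}$, and the second concentrates at the origin as $N\to\infty$.

The measure $\gamma_{a,b}$ is defined by its marginals. On a finite set $S$ of modes, it has the density
\begin{equation}\label{marg}
\frac{\rho_{S^c}(a-M_S,\,b-P_S)}{\rho_\Z(a,b)}
\end{equation}
with respect to $\gamma$. In particular, its marginal on $S_N$ has the form $\varrho_N(M_N,P_N)e^{-H_2}du$, where $du$ is Lebesgue measure on $\C^{S_N}$.

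\begin{lemma}\label{L:wiener}
Let $a>0$ and $b\in\R$.
\begin{itemize}
\item[(i)] Under $\gamma_{a,b}$, we have $(M_N,P_N)\to(a,b)$ in probability, and $e^{c\|u\|_Y}$ is integrable for every $c$.
\item[(ii)] For $\phi\in\cC$, we have $\E_{\gamma_{a,b}}[\phi\,|\,M_N,P_N]\to\E_{\gamma_{a,b}}[\phi]$ in $L^1(\gamma_{a,b})$.
\item[(iii)] Let $\mu\ll\gamma_{a,b}$ be a probability measure. As the integer $\Ld$ tends to infinity, the variables $\Ld^2|u_{j\Ld}|^2$, $j\ge1$, converge jointly in law under $\mu$ to independent exponential variables with means $j^{-2}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By \eqref{marg}, the pair $(a-M_N,b-P_N)$ has the density
\[
\rho_{S_N}(a-x,b-y)\rho_{S_N^c}(x,y)/\rho_\Z(a,b)\le C\rho_{S_N^c}(x,y),
\]
which concentrates at the origin. Again by \eqref{marg}, the law of the even modes is at most $C$ times their law under $\gamma$, and the same holds for the odd modes. Since $\gamma(Y)=1$, Fernique's theorem and the Cauchy--Schwarz inequality give the exponential moments.

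(ii) If $\phi$ depends on the modes in $S\subset S_N$, the conditional expectation is the value at $(x,y)=(M_N,P_N)$ of
\[
\rho_{S_N}(x,y)^{-1}\int\phi\,\rho_{S_N\setminus S}(x-M_S,y-P_S)\,d\gamma .
\]
It is bounded, and it converges by (i) and the uniform convergence of the densities.

(iii) By approximation, we may assume that $d\mu/d\gamma_{a,b}$ is bounded and depends on a finite set $S$. Let $B$ consist of the first few multiples of $\Ld$. Then $(M_B,P_B)\to0$ in $\gamma$-probability. So the density \eqref{marg} for $S\cup B$ converges in $L^1(\gamma)$ to the one for $S$. The claim follows, since it holds under $\gamma$ and the modes in $B$ are independent of those in $S$.
\end{proof}

\subsection{The flow and its dependence on the potential}

We call a symmetric $C^2$ function $U$ on $Y$ \emph{admissible} if for each $a$ there is a constant $C$ such that
\begin{equation}\label{adm}
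U(u)\ge-C(1+\|u\|_Y),\qquad\|D^2U(u)\|_{L^2}\le C\omega(u)\qquad\text{when }M(u)\le a .
\end{equation}
Symmetry gives $\nabla U(0)=0$. Hence, on the same set,
\begin{equation}\label{lip}
\|\nabla U(u)\|_{L^2}\lesssim\omega(u),\qquad
\|\nabla U(u)-\nabla U(v)\|_{L^2}\lesssim(\omega(u)+\omega(v))\|u-v\|_{L^2}.
\end{equation}
We write $U_j\rightsquigarrow U$ if \eqref{adm} holds uniformly in $j$, and $U_j(u)\to U(u)$ and $\nabla U_j(u)\to\nabla U(u)$ in $L^2$ for every $u\in Y$. For example, $U\circ\Pi_N\rightsquigarrow U$.

Fix $(a,b)$, and let $\mu_U=Z^{-1}e^{-U}\gamma_{a,b}$. By Lemma \ref{L:wiener}, this is a probability measure. If $U_j\rightsquigarrow U$, then the densities of $\mu_{U_j}$ converge to that of $\mu_U$ in $L^q(\gamma_{a,b})$ for every finite $q$.

\begin{lemma}\label{L:flow}
If $U$ is admissible, then the conclusions of Theorem \ref{thm1} hold for the equation $iu_t+u_{xx}=\nabla U(u)$ and the measure $\mu_U$. If $U_j\rightsquigarrow U$, then the corresponding solutions converge in $C([-T,T];L^2)$, in $\gamma_{a,b}$-probability, for every $T$.
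\end{lemma}

\begin{proof}
Solutions in the stated class conserve the mass, so uniqueness follows from \eqref{lip} and Gronwall's inequality. If $U$ depends on finitely many modes, the flow exists globally. It preserves $\mu_U$, by Liouville's theorem applied to the marginals $\varrho_N(M_N,P_N)e^{-H_2-U}du$.

Suppose now that $U_j\rightsquigarrow U$, and that the first assertion is known for each $U_j$. Let $u^j$ be the solutions with common initial data. Gronwall's inequality gives
\begin{align*}
\sup_{|t|\le T}\|u^j-u^l\|_{L^2}\le{}&\exp\Big(C\int_{-T}^T\big(\omega(u^j)+\omega(u^l)\big)dt\Big)\\
&\times\int_{-T}^T\|(\nabla U_j-\nabla U_l)(u^l)\|_{L^2}\,dt .
\end{align*}
Each $u^j$ is stationary under $\mu_{U_j}$, and these measures converge in total variation to a measure equivalent to $\gamma_{a,b}$. Hence the first factor is tight, and the second tends to zero in probability as $j,l\to\infty$.

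It follows that $u^j$ has a limit $u$, and that $u(t)$ has law $\mu_U$ if $u(0)$ does. In particular, $\omega(u)$ is locally integrable in time. By \eqref{lip}, we can pass to the limit in Duhamel's formula. The group property follows from uniqueness. Applying this argument first to $U_j=U\circ\Pi_j$, and then to a general sequence, proves both assertions.
\end{proof}

Let $W\in\cW$. Functions in $\cC$ are bounded on $\{M\le a\}$. Hence, for every $\eta>0$, we have $|W|\le\eta(\|u\|_{L^p}^p+\|u\|_Y)+C_\eta$ on this set. Thus $V+W$ is admissible, and Theorem \ref{thm1} follows. In the same way, $W_j\to W$ in $\cW$ implies $V+W_j\rightsquigarrow V+W$.

\section{Proof of Theorem \ref{thm2}: Generic ergodicity}

\subsection{Reduction to a density statement}

Consider a real stationary process $F(u(t))$ with correlation function $R(t)=\E[F(u(0))F(u(t))]=\int e^{it\nu}d\sigma(\nu)$. Put
\begin{equation}\label{Gamma}
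\Gamma_T=\frac1{T^2}\int_0^T\!\!\int_0^T|R(t-t')|^2dt\,dt'
=\iint\Big(\frac{\sin(T(\nu-\nu')/2)}{T(\nu-\nu')/2}\Big)^2d\sigma(\nu)\,d\sigma(\nu').
\end{equation}
Then $\Gamma_T\ge\sum_\nu\sigma(\{\nu\})^2$, with equality in the limit $T\to\infty$. Subtracting from $F$ its mean can only decrease $\Gamma_T$. Moreover, if $|F|\le1$, then
\begin{equation}\label{wiener}
\Gamma_T\le\sup_{\nu\in\R}\E\Big|\frac1T\int_0^Te^{-i\nu t}F(u(t))\,dt\Big| ,
\end{equation}
since the inner integral in \eqref{Gamma} is the second moment of this average.

For $F\in\cC$ with $|F|\le\frac12$, let $\Gamma_T(F;W,a,b)$ be \eqref{Gamma} for the observable $F-\int F\,d\mu^W_{a,b}$ under \eqref{NLSW}. It is continuous in $W$ by Lemma \ref{L:flow}. It is measurable in $(a,b)$, being a limit of finite dimensional integrals. Hence the sets
\[
\Big\{W\in\cW:\ \int\Gamma_T(F;W,a,b)\,d\pi<\eps\ \text{ for some }T\Big\}
\]
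are open. Let $\eps\to0$ along a sequence, and let $F$ range over a countable family whose span is locally uniformly dense in the smooth functions on each $\C^{S_N}$. The intersection of the resulting sets consists exactly of those $W$ for which the flow is weakly mixing for $\pi$-almost every $(a,b)$. By Baire's theorem, it suffices to prove the following.

\begin{proposition}\label{P:dense}
Let $W_0\in\cC_{\rm sym}$, $k\ge2$ and $0<\eps<\frac14$. Let $F\in\cC$ with $|F|\le\frac12$. Then there are $W\in\cC_{\rm sym}$ and $T>0$ such that
\[
\|W-W_0\|_k\le C_0\eps,\qquad\int\Gamma_T(F;W,a,b)\,d\pi\le C_0\eps ,
\]
where $C_0$ depends only on $p$, $s$ and $r$.
\end{proposition}

In the rest of the paper we write
\[
U=V+W_0,\qquad H=H_2+U,\qquad\mu=\mu^{W_0}_{a,b},\qquad F_0=F-\int F\,d\mu .
\]

\subsection{Observables as divergences}

Let $\mathcal Z$ be the space of vector fields $Z=\sum_ig_iX_{G_i}$, where the sum is finite, $g_i\in\cC$ and $G_i\in\cC_{\rm sym}$. Such a field has finitely many components. So $ZH$ is well defined, and $\dv Z=\sum_iX_{G_i}g_i$.

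The space $\mathcal Z$ contains every smooth field with compact support in $(\C\setminus\{0\})^{S_N}$ that is tangent to the level sets of $(M_N,P_N)$. Indeed, these level sets are spanned by the fields $\partial_{\theta_n}=X_{I_n}$ and $\sum c_n\partial_{I_n}$, where the $c_n$ are integers with $\sum c_n=\sum nc_n=0$. The angle $\psi=\sum c_n\theta_n$ is symmetric, and $\sum c_n\partial_{I_n}=\sin\psi\,X_{\cos\psi}-\cos\psi\,X_{\sin\psi}$. A cutoff in the actions makes these Hamiltonians smooth.

\begin{lemma}\label{L:div}
For every $(a,b)$ and $\eta>0$, there is $Z\in\mathcal Z$ such that
\[
\|F_0-\dv Z\|_{L^1(\mu)}+\|ZH\|_{L^1(\mu)}<\eta .
\]
\end{lemma}

\begin{proof}
{\bf Step 1.} We first show that $F_0$ lies in the $L^1(\mu)$-closure of $\{\dv Z-ZH:Z\in\mathcal Z\}$. By duality, it suffices to prove that a bounded function $\Theta$ annihilating this space is constant.

Replace $Z$ by $\phi(U\circ\Pi_N)Z$, where $\phi$ is smooth and $\phi,\phi'$ are bounded. Letting $N\to\infty$, we get
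\[
\int\Theta\,\big[\phi(U)(\dv Z-ZH_2)+(\phi'-\phi)(U)\,ZU\big]\,d\mu=0 .
\]
Now let $\phi$ and $\phi'$ converge to the exponential function, with $|\phi|,|\phi'|\le\exp$. By dominated convergence, $\int\Theta\,(\dv Z-ZH_2)\,d\gamma_{a,b}=0$.

Let $\Theta_N=\E_{\gamma_{a,b}}[\Theta\,|\,\Pi_Nu]$. For the compactly supported tangent fields described above, the last identity says that
\[
\int\Theta_N\varrho_N\dv(e^{-H_2}Z)\,du=0 .
\]
The level sets of $(M_N,P_N)$ in $(\C\setminus\{0\})^{S_N}$ are products of a torus and a convex set, hence connected. Therefore $\Theta_N$ is a function of $(M_N,P_N)$. For $\phi\in\cC$ and large $N$, Lemma \ref{L:wiener}\,(ii) now gives, with expectations under $\gamma_{a,b}$,
\[
\E[\phi\Theta]=\E\big[\E[\phi\,|\,M_N,P_N]\,\Theta_N\big]\longrightarrow\E[\phi]\,\E[\Theta].
\]
So $\Theta$ is constant.

{\bf Step 2.} We remove the term $ZH$ by using high modes as a heat reservoir. Let $\partial=\partial_1-2\partial_2+\partial_3$ on $\R^3$. Let $x=(x_1,x_2,x_3)$ have independent exponential components with means $1,\frac14,\frac19$. Choose $\alpha\in C_c^\infty((0,\infty)^3)$ with $2\E\alpha(x)=1$. Integration by parts gives $\E\,\partial\alpha(x)=(1-8+9)\E\alpha(x)=1$.

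For an integer $l$, use the coordinates $x_j=l^2|u_{jl}|^2$, $j=1,2,3$, and set $Z_l=\alpha(x)\partial$, with the angles held fixed. Then $Z_l\in\mathcal Z$, and
\[
\dv Z_l=\partial\alpha(x),\qquad Z_lH_2=2\alpha(x),\qquad|Z_lU|\lesssim\omega(u)/l .
\]
Put $\bar Z=m^{-1}\sum_{j=1}^mZ_{4^j\Ld}$. We let $\Ld\to\infty$ and then $m\to\infty$. By Lemma \ref{L:wiener}\,(iii) and the law of large numbers, both $\dv\bar Z$ and $\bar ZH$ tend to $1$ in $L^1(\mu)$.

Take $Z$ from Step 1, with $\dv Z-ZH$ close to $F_0$, and take $\phi\in\cC$ close to $ZH$ in $L^1(\mu)$. For large $\Ld$ we have $\bar Z\phi=0$. The field $Z'=Z-\phi\bar Z$ then satisfies
\[
\dv Z'=\dv Z-\phi\dv\bar Z,\qquad Z'H=ZH-\phi\,\bar ZH,
\]
and has the required properties.
\end{proof}

\subsection{Decoupling finitely many high modes}

Fix $d\ge1$, and fix $L$ so that $W_0$ depends only on the modes in $S_L$. For a large integer $\Ld$, let
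\[
\cB=\{\Ld,2\Ld,\dots,(4d+3)\Ld\}.
\]
Write $u=\ell+v+z$, where $\ell=\Pi_Lu$ and $z$ is the part of $u$ with frequencies in $\cB$. Define
\[
U^\dec(u)=V(u-z)+W_0(u)+\frac p2\,M_\cB\int_\T|\ell|^{p-2},\qquad H^\dec=H_2+U^\dec .
\]
This Hamiltonian involves the modes in $\cB$ only through $H_2$ and their total mass. As $\Ld\to\infty$, we have $U^\dec\rightsquigarrow U$, because
\begin{equation}\label{z}
\|z\|_{L^\infty}\le C_d\|z\|_{L^2}\le C_d\Ld^{-s}\|u\|_{H^s}.
\end{equation}

\begin{lemma}\label{L:dec}
For large $\Ld$, there is a symplectic diffeomorphism $\Psi$ with the following properties. It involves finitely many modes, commutes with the symmetries, and preserves $M$ and $P$. On bounded sets of $L^2$, the map $\Psi-\mathrm{id}$ and each of its derivatives are $O(\Ld^{-1})$. The function $W^\flat=H^\dec\circ\Psi-H$ satisfies
\[
\limsup_{\Ld\to\infty}\|W^\flat\|_k\le C_0L^{-\kappa}.
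\]
Moreover, for each $a$ and $\Ld$, we have $|W^\flat|\lesssim(1+\|u\|_{L^p})^{p-1}$ and $\|D^2W^\flat\|_{L^2}\lesssim\omega$ on $\{M\le a\}$.
\end{lemma}

\begin{proof}
Expand $V(u)-V(u-z)$ in $\ell,v,z$ and their conjugates. Each term contains a factor $z$ or $\bar z$. We call the factors $v,z,\bar v,\bar z$ \emph{high}. Terms with exactly one high factor vanish when $\Ld>pL$. Among the terms with two high factors, those containing $|u_n|^2$ with $n\in\cB$ add up to the last term of $U^\dec$. Hence
\[
H=H^\dec+Q+\mathcal R,
\]
where $Q$ collects the remaining terms with two high factors, and $\mathcal R$ those with at least three.

We claim that $\mathcal R$ is small. In its Hessian, at least one high factor is left undifferentiated. So \eqref{bern} and \eqref{z} give
\[
\|D^2\mathcal R(u)\|_{L^2}\le(C_0L^{-\kappa}+C\Ld^{-s})\,\omega(u).
\]
Since $H^s\subset L^p$, it follows from \eqref{z} that $\mathcal R$ is given by a $p$-linear form on $H^s$ of norm $O(\Ld^{-s})$. Finally, when $\|u\|_{L^2}\le k$, for every $\eta>0$ we have
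\[
|\mathcal R|\le C\|z\|_{L^2}\|u\|_{L^p}^{p-1}\le\eta\|u\|_{L^p}^p+C_\eta\Ld^{-s}\|u\|_Y .
\]
Thus $\limsup_\Ld\|\mathcal R\|_k\le C_0L^{-\kappa}$.

The term $Q$ need not be small, but it is nonresonant. It is a sum of Fourier monomials whose number and coefficients are bounded independently of $\Ld$. Up to conjugation, the high factors of such a monomial are $u_n\bar u_{n'}$ with $0<|n-n'|\le pL$, or $u_nu_{n'}$ with $|n+n'|\le pL$, where $n\in\cB$. For large $\Ld$, its frequency under the linear flow therefore has modulus at least $\Ld$. Dividing by these frequencies, we find a real symmetric polynomial $G$, with coefficients $O(\Ld^{-1})$, such that $X_GH_2=Q$.

Let $\Psi_t$ be the flow of $X_G$, which is global because it preserves the mass. Put $\Psi=\Psi_1$. Then
\[
W^\flat=-\mathcal R+\int_0^1(Q\circ\Psi_t-Q)\,dt+(U^\dec\circ\Psi-U^\dec).
\]
The map $\Psi_t-\mathrm{id}$ takes values in a space spanned by boundedly many modes of frequency $O(\Ld)$. On bounded sets of $L^2$, this map and its derivatives are therefore $O(\Ld^{-1})$ with values in $L^\infty$, and $O(\Ld^{s-1})$ with values in $H^s$. By the chain rule, the last two terms tend to zero in $\|\cdot\|_k$. The final two bounds in the lemma follow from the same formulas.
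\end{proof}

\subsection{The clock}

We now fix the data of the construction, in the following order.

Let $d=2k+6$. From now on $I_j$ and $\theta_j$ denote the action and the angle of the mode $j\Ld\in\cB$, and $x_j=\Ld^2I_j$. We equip the $x_j$ with the limiting exponential law of Lemma \ref{L:wiener}\,(iii).

Choose $\chi_0\in C_c^\infty((0,\infty)^3)$, with $0\le\chi_0\le1$ and $\E[1-\chi_0(x_1,x_2,x_3)]\le\eps$. Choose $\chi\in C_c^\infty((0,\infty)^3)$ equal to $1$ near the support of $\chi_0$. Choose $\zeta\in C_c^\infty((0,\infty)^{4d}\times(0,1)^d)$ equal to $1$ on an open set $\cO'$ of probability at least $1-\eps$. Here the first $4d$ variables are $x_4,\dots,x_{4d+3}$, and the last $d$ are independent and uniform. Let $\beta\in C_c^\infty(0,1)$ have integral one.

Apply Lemma \ref{L:div} with $\eta=\eps/(1+\|\partial\chi_0\|_\infty)$. By separability, the field $Z$ can be taken from a countable family independent of $(a,b)$. Hence finitely many fields suffice for all $(a,b)$ in a set of $\pi$-measure at least $1-\eps$. We call these parameters \emph{good}. List the Hamiltonians occurring in these fields as $G_1,\dots,G_q$, and put $G_0=0$. For each good $(a,b)$ we thus have a field $Z=\sum_{i=1}^qg_iX_{G_i}$ as in the lemma. Finally, fix $L$ with $L^{-\kappa}\le\eps$, such that $F$, $W_0$ and all the $g_i$ and $G_i$ depend only on the modes in $S_L$.

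The fast hand and the dials of the clock are the symmetric angles
\[
\vartheta=\theta_1-2\theta_2+\theta_3,\qquad
\varphi_j=\theta_{4j+3}-3\theta_{4j+2}+3\theta_{4j+1}-\theta_{4j},\quad1\le j\le d .
\]
Use them as coordinates in place of $\theta_3$ and $\theta_{4j+3}$. The conjugate actions are $J=I_3$ and $J_j=I_{4j+3}$. The actions conjugate to $\theta_1$ and $\theta_2$ become $I_1-J$ and $I_2+2J$. In these canonical coordinates, $M$ and $P$ do not depend on $J$ or $J_j$. The Hamiltonian $H^\dec$ depends on them only through the term $\Omega J$, where $\Omega=2\Ld^2$.

For large $K$, choose distinct primes $K_1,\dots,K_d\in[K,2K]$, and put
\[
\mathcal K=\prod_jK_j,\qquad\cJ=J+\sum_j\frac{J_j}{K_j},\qquad\delta=K^{-k-2}.
\]
Taking $\vartheta\in[0,2\pi)$, write
\[
\frac{K_j\varphi_j-\vartheta}{2\pi}=m_j+\varsigma_j,\qquad m_j\in\Z/K_j\Z,\quad\varsigma_j\in[0,1).
\]
By the Chinese remainder theorem, we may regard $m=(m_j)$ as an element of $\Z/\mathcal K\Z$. We call it the \emph{reading} of the clock. Given a table of labels $\xi:\Z/\mathcal K\Z\to\{0,\dots,q\}$, define
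\begin{gather*}
w^\xi=\delta\,\Omega K\beta(K\vartheta)\,\zeta(x_4,\dots,x_{4d+3},\varsigma)\,\chi(\hat x)\,G_{\xi(m)}(u),\\
\hat x=(x_1,x_2,x_3)+\Ld^2(\cJ-J)(1,-2,1),
\end{gather*}
and
\[
H^0=H^\dec+\Omega(\cJ-J),\qquad H^\xi=H^0+w^\xi .
\]
On the support of $\zeta$, we have $\hat x=(x_1,x_2,x_3)+O(K^{-1})$. So for large $K$, the function $w^\xi$ vanishes near all the singularities of the coordinates, and it belongs to $\cC_{\rm sym}$. Each derivative of $w^\xi$ costs at most a factor $CK$. Hence, for fixed $\Ld$ and uniformly in $\xi$,
\begin{equation}\label{small}
H^\xi-H^\dec=O(K^{-1})\quad\text{in $C^k$, on bounded sets of $L^2$.}
\end{equation}

We study $H^\xi$ through its Galerkin truncation on $\C^{S_N}$, where $N$ is so large that $S_N$ contains all the modes involved in $\Psi$ and $w^\xi$. We keep the same notation for the truncated Hamiltonians. Let $\mu^\xi$ be the invariant probability measure proportional to $\varrho_Ne^{-H^\xi}du$, and let $\mu^0$ correspond to $H^0$. Then $d\mu^\xi/d\mu^0=1+O(\delta K)$. Under $\mu^0$, the angles of the modes in $\cB$ are uniform and independent of each other and of all the other variables.

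Below, $o(1)$ denotes a quantity whose upper limit is zero, for fixed $(a,b)$, when first $N\to\infty$, then $K\to\infty$, and finally $\Ld\to\infty$. Unless stated otherwise, $C$ may depend on $\Ld$ and $(a,b)$, but not on $K$, $N$ or $\xi$. In this iterated limit, $\mu^0$ converges to $\mu$ in total variation when viewed as a measure on $Y$. All moments of $\omega$ remain bounded, and $ZH^0\to ZH$ in $L^1$.

Let $\cO$ be the set on which $I_1I_2I_3\ne0$ and the argument of $\zeta$ lies in $\cO'$. By Lemma \ref{L:wiener}\,(iii),
\begin{equation}\label{O}
\mu^0(\cO)\ge1-\eps-o(1).
\end{equation}
On $\cO$, the function $w^\xi$ is locally independent of the $\varphi_j$, and it depends on $J$ and $J_j$ only through $\cJ$. So $x_4,\dots,x_{4d+3}$, $I_1-J$ and $I_2+2J$ are conserved, and
\begin{equation}\label{sync}
\dot\vartheta=\Omega+\partial_\cJ w^\xi=\Omega(1+O(\delta K)),\qquad\dot\varphi_j=\dot\vartheta/K_j .
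\end{equation}
It follows that $\varsigma$ is conserved and that $\cO$ is invariant. \emph{The reading $m$ increases by exactly one at each turn of $\vartheta$}, whatever the other modes do. We call such a turn a \emph{tick}.

Consider the sections $\Sigma=\cO\cap\{\vartheta=0\}$ and $\Sigma'=\cO\cap\{\vartheta=1/K\}$. The function $w^\xi$ vanishes near both. Hence the normalized flux measures $\lambda$ and $\lambda'$ of $\mu^\xi$ through them do not depend on $\xi$. They are the conditional laws of $\mu^0$ on these sections.

Let $A_i:\Sigma\to\Sigma'$ be the passage map for the constant table $\xi\equiv i$. Let $B:\Sigma'\to\Sigma$ be the passage map for the rest of the tick, which does not depend on the label. Conservation of flux gives
\begin{equation}\label{flux}
(A_i)_*\lambda=\lambda',\qquad B_*\lambda'=\lambda .
\end{equation}
For a general table, the return map at reading $m$ is $B\circ A_{\xi(m)}$.

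The next lemma computes the effect of one kick. Put $\tilde g_i=\chi_0(x_1,x_2,x_3)\,g_i$ and $\tau=1/(K\Omega)$.

\begin{lemma}\label{L:kick}
Let $(a,b)$ be good. Then
\[
\Big\|F_0-\delta^{-1}\sum_{i=1}^q(\tilde g_i\circ A_i-\tilde g_i\circ A_0)\Big\|_{L^1(\lambda)}\le C_0\eps+o(1).
\]
Moreover, for large $K$, every passage from $\Sigma$ to $\Sigma'$ that ends in the support of $\chi_0$ takes time exactly $\tau$.
\end{lemma}

\begin{proof}
A passage lasts $O(K^{-1})$, and $|\dot J|\le C\delta K^2$. So $J$ changes by $O(\delta K)$. It suffices to consider starting points for which $(x_1,x_2,x_3)$ is within $K^{-1}$ of the support of $\chi_0$, since $\tilde g_i\circ A_i$ and $\tilde g_i\circ A_0$ vanish at all others. For such points, $\chi(\hat x)=1$ in a neighborhood of the whole passage. Hence $\vartheta=\Omega t$, which proves the last assertion.

Let $y(t)$ and $y^0(t)$ be the parts outside $\cB$ of the solutions with labels $i$ and $0$. Since $M_\cB$ is conserved, they solve the same equation, except that $y$ is subject to the additional force $\delta\tau^{-1}\beta(t/\tau)X_{G_i}(y)$.

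At each $t\in[0,\tau]$, the law of either solution is dominated by a flux measure. So all moments of $\omega(y(t))$ and $\omega(y^0(t))$ are bounded uniformly in $K$ and $N$. By Chebyshev's inequality, the event
\[
\int_0^\tau\big(\omega(y)+\omega(y^0)\big)dt\le K^{-1/2}
\]
fails with probability $O(K^{-l})$, for every $l$. Its complement is thus negligible compared with $\delta$.

On this event, \eqref{lip} and Gronwall's inequality give $\|y-y^0\|_{L^2}\le C\delta$. Duhamel's formula then yields
\begin{gather*}
\Pi_L(y-y^0)(\tau)=\delta X_{G_i}(y(0))+O(\delta K^{-1/2}),\\
\|y(t)-y(0)\|_{L^2}\le CK^{-s/2}(1+\|y(0)\|_{H^s}).
\end{gather*}
For the label $0$, the action $J$ is constant. For the label $i$, we integrate $\dot J=-\partial_\vartheta w^\xi$ by parts and use $\frac d{dt}G_i=-X_{G_i}H^0$. This gives
\[
J(\tau)-J(0)=-\frac\delta\Omega\int_0^\tau\tau^{-1}\beta(t/\tau)\,(X_{G_i}H^0)(y(t))\,dt .
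\]
By \eqref{lip} and the moment bounds, replacing $y(t)$ by $y(0)$ here costs $O(\delta K^{-s/2})$ in $L^1$.

We have $\partial_J\chi_0=\Ld^2\partial\chi_0$ and $\Omega=2\Ld^2$. So Taylor's formula shows that
\[
\delta^{-1}(\tilde g_i\circ A_i-\tilde g_i\circ A_0)-\Big(\chi_0X_{G_i}g_i-\tfrac12(\partial\chi_0)\,g_iX_{G_i}H^0\Big)\longrightarrow0
\]
in $L^1(\lambda)$ as $K\to\infty$, uniformly in $N$. The sum over $i$ of the terms in large parentheses is $\chi_0\dv Z-\frac12(\partial\chi_0)ZH^0$. By the choice of $\chi_0$ and $Z$, it is within $2\eps+o(1)$ of $F_0$ in $L^1(\mu^0)$. Neither function depends on $\vartheta$, so the lemma follows from \eqref{O}.
\end{proof}

\subsection{Time averages}

Let the labels $\xi(m)$ be independent and uniformly distributed in $\{0,\dots,q\}$. Given $\xi$, let $u(t)$ be the solution for $H^\xi$ with initial law $\mu^\xi$. This is a stationary process, both for fixed $\xi$ and after averaging over $\xi$. Put
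\[
n_0=K^{2k+5},\qquad T=2\pi n_0/\Omega .
\]
Our choice of parameters gives
\begin{equation}\label{scales}
\delta\sqrt{n_0}=K^{1/2},\qquad n_0/\mathcal K\le K^{-1}.
\end{equation}

\begin{lemma}\label{L:avg}
Let $(a,b)$ be good. With the expectation taken over both $\xi$ and the initial data,
\[
\sup_{\nu\in\R}\E\Big|\frac1T\int_0^Te^{-i\nu t}F_0(u(t))\,dt\Big|\le C_0\eps+o(1).
\]
\end{lemma}

\begin{proof}
{\bf Step 1.} First start the solution on $\Sigma$, with law $\lambda$ and independently of $\xi$. Let $\mathsf x_j\in\Sigma$ be its position at the beginning of the $j$th tick, reached at time $t_j$. Let $\sigma_j$ be the label of this tick, and put $\mathsf y_j=A_{\sigma_j}\mathsf x_j$.

Since $n_0<\mathcal K$, the first $n_0$ readings are distinct. So $\sigma_0,\dots,\sigma_{n_0-1}$ are independent, uniform, and independent of $\mathsf x_0$. By \eqref{flux}, conditionally on these labels, each $\mathsf x_j$ has law $\lambda$ and each $\mathsf y_j$ has law $\lambda'$. In particular, $\sigma_j$ is independent of
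\[
\mathcal G_j=\sigma(\mathsf y_j,\sigma_{j+1},\dots,\sigma_{n_0-1}),
\]
and these $\sigma$-fields decrease with $j$. Define
\[
\Delta_j=e^{-i\nu t_j}\sum_{l=1}^q(\ind_{\sigma_j=l}-\ind_{\sigma_j=0})\,\tilde g_l(\mathsf y_j),\qquad0\le j<n_0 .
\]

If $\Delta_j\ne0$, then $\mathsf y_j$ is reached at time $t_j+\tau$, by Lemma \ref{L:kick}. The time that elapses from $\mathsf y_j$ to $\mathsf x_{n_0}$ is $\mathcal G_j$-measurable. Hence $e^{i\nu t_{n_0}}\Delta_j$ has conditional mean zero given $\mathcal G_j$. It is also $\mathcal G_{j-1}$-measurable when $j\ge1$. These bounded variables are therefore orthogonal, and
\[
\E\Big|\sum_j\Delta_j\Big|^2\le Cn_0 .
\]

In the forward direction, we have
\[
\E[\Delta_j\,|\,\mathsf x_0,\sigma_0,\dots,\sigma_{j-1}]
=\frac{e^{-i\nu t_j}}{q+1}\sum_{l=1}^q(\tilde g_l\circ A_l-\tilde g_l\circ A_0)(\mathsf x_j).
\]
The differences between $\Delta_j$ and these conditional means are bounded martingale differences. Hence the sum of the conditional means also has second moment at most $Cn_0$. We divide by $\delta n_0$, and use Lemma \ref{L:kick} and \eqref{scales}. Uniformly in $\nu$, we obtain
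\begin{equation}\label{disc}
\E\Big|\frac1{n_0}\sum_{j<n_0}e^{-i\nu t_j}F_0(\mathsf x_j)\Big|
\le C_0\eps+o(1)+\frac C{\delta\sqrt{n_0}}=C_0\eps+o(1).
\end{equation}

{\bf Step 2.} We return to the stationary process. The function $F_0$ depends only on the modes in $S_L$. So \eqref{lip} and stationarity give $\E|\frac d{dt}F_0(u(t))|\le C_1$ for large $K$ and $N$, with $C_1$ independent of $\Ld$. For $|\nu|\ge\Ld$, integration by parts bounds the expectation in the lemma by $(C_1+2/T)/\Ld=o(1)$.

Let $|\nu|\le\Ld$. By \eqref{O}, we may condition on $\cO$ at a cost of $C_0\eps+o(1)$. By \eqref{sync}, every tick lasts $2\pi\Omega^{-1}(1+O(\delta K))$. For each $\xi$, the first point at which the solution meets $\Sigma$ has the law $\lambda$ weighted by the length of the preceding tick. This law is within $o(1)$ of $\lambda$ in total variation, so \eqref{disc} applies.

It remains to replace $e^{-i\nu t}F_0(u(t))$ on each tick by its value at the beginning of the tick. The resulting error in the time average has mean $O((\Ld+C_1)/\Omega)=o(1)$.
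\end{proof}

\subsection{Conclusion}

We finish the proof of Proposition \ref{P:dense}. Let $R_\xi(t)$ be the correlation function of $F_0$ for the truncated flow of $H^\xi$. Let $\Gamma^\xi_T$ be the corresponding quantity \eqref{Gamma}. By Lemma \ref{L:avg} and \eqref{wiener}, the averaged correlation function $\E_\xi R_\xi$ satisfies $\Gamma_T\le C_0\eps+o(1)$ for good $(a,b)$.

We next bound the fluctuations in $\xi$. Up to an error $C_0\eps+o(1)$, we may compute $R_\xi(t)$ with the initial law $\mu^0(\,\cdot\,|\,\cO)$. Under this law the initial reading is uniform. So the result has the form $\mathcal K^{-1}\sum_mc_m(t)$, with $|c_m(t)|\le1$. For $0\le t\le T$, the term $c_m(t)$ depends only on $\xi(m),\dots,\xi(m+2n_0)$. By \eqref{scales}, the variance of this average is at most $(4n_0+1)/\mathcal K=o(1)$. Consequently,
\begin{equation}\label{final}
\E_\xi\Gamma_T^\xi\le C_0\eps+o(1)\qquad\text{for good }(a,b).
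\end{equation}

Now undo the normal form. Put $W^\xi=H^\xi\circ\Psi-H$, where $H^\xi$ is no longer truncated. By Lemma \ref{L:dec} and \eqref{small}, $U+W^\xi$ is admissible. Moreover,
\begin{equation}\label{finalsmall}
\|W^\xi\|_k\le C_0\eps
\end{equation}
for every $\xi$, if $\Ld$ is large and $K$ is large depending on $\Ld$.

The map $\Psi$ is symplectic on $\C^{S_N}$ and preserves $M_N$ and $P_N$. It therefore conjugates the truncated flow of $H+W^\xi$, together with its Gibbs measure, to that of $H^\xi$. Since $F_0\circ\Psi-F_0=O(\Ld^{-1})$, the estimate \eqref{final} also holds for the truncated flow of $H+W^\xi$. It remains true when the observable is recentered.

The time $T$ depends neither on $N$ nor on $(a,b)$. We let $N\to\infty$ using Lemma \ref{L:flow}, and integrate over $(a,b)$. Since $\Gamma_T\le1$, and the parameters that are not good have $\pi$-measure at most $\eps$, Fatou's lemma gives
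\[
\limsup_{\Ld\to\infty}\ \limsup_{K\to\infty}\ \E_\xi\int\Gamma_T(F;W_0+W^\xi,a,b)\,d\pi\le C_0\eps .
\]
We fix $\Ld$, then $K$, and then a table $\xi$, such that \eqref{finalsmall} holds and this integral is at most $2C_0\eps$.

Finally, set $W_N=W_0+W^\xi\circ\Pi_N\in\cC_{\rm sym}$. The uniform boundedness of $\Pi_N$ gives $\|W_N-W_0\|_k\lesssim\eps$. By the last two bounds in Lemma \ref{L:dec}, we have $V+W_N\rightsquigarrow U+W^\xi$. Lemma \ref{L:flow} and dominated convergence show that $W=W_N$ satisfies both inequalities of Proposition \ref{P:dense} for large $N$, after enlarging $C_0$. This completes the proof of Theorem \ref{thm2}. \qed

\end{document}
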